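\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\title[Convex Curves and the Hitchin Component]{Complements of Convex Curves
and the Hitchin Component for $\mathrm{PSL}_n(\mathbf{R})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hN}{\widehat{N}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\hol}{\mathrm{hol}}
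\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed oriented surface of genus at least two, with unit
tangent bundle $S\Sigma$. For every $n\geq 5$ we identify the Hitchin
component for $\PSL_n(\RR)$ with the moduli space of real projective
structures on $S\Sigma\times S^{n-4}$ that are foliated by complements of
convex curves. Up to finite covers, these are the only closed projective
manifolds with such a foliation whose holonomy is not virtually solvable.
This extends to all $n$ the theorem of Guichard and Wienhard for $n=4$, from
which we also remove the hypothesis on the orbits of the geodesic flow.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$ and
$\G=\pi_1(\Sigma)$. In \cite{Hitchin} N.~Hitchin proved that the deformations
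of Fuchsian representations of $\G$ into $\PSL_n(\RR)$ form a ball
$\mathcal T^n(\Sigma)$, and he asked for its geometric meaning. For $n=2$ it
parametrizes hyperbolic structures on $\Sigma$, and for $n=3$, by S.~Choi and
W.~Goldman \cite{CG}, convex projective structures. For $n=4$, O.~Guichard and
A.~Wienhard \cite{GW} showed that it parametrizes the projective structures on
the unit tangent bundle $S\Sigma$ in which the orbits of the geodesic flow are
straight and the weakly stable leaves are properly convex plane domains. They
raised the problem of finding the right structures for general $n$. Our main
result gives an answer.

\begin{thmintro}\label{intro:main}
For every $n\geq5$, the holonomy map is a homeomorphism from the moduli space
of marked convex foliated projective structures on $S\Sigma\times S^{n-4}$ onto
the Hitchin component for $\PSL_n(\RR)$.
\end{thmintro}

Here is what these structures are (see Section~\ref{sec:structures} for
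details). A properly embedded curve in an affine space of dimension $k$ is
\emph{convex} if no hyperplane meets it in more than $k$ points. A projective
manifold of dimension at least four is \emph{convex foliated} if it has a
foliation of codimension one such that, in the holonomy cover,
\begin{itemize}
\item each leaf is developed injectively into a projective hyperplane, and
\item its image is the complement of a convex curve in an affine chart of that
hyperplane.
\end{itemize}
Nothing is assumed about the topological type of the foliation, its transverse
regularity, or the holonomy. With Hitchin's theorem we get

\begin{corintro}
The moduli space of marked convex foliated projective structures on
$S\Sigma\times S^{n-4}$ is a ball of dimension $(n^2-1)(2g-2)$.
\end{corintro}

In fact the manifold need not be prescribed either. The surface can be
recovered from the condition on the leaves.

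\begin{thmintro}\label{intro:class}
Let $M$ be a closed connected convex foliated projective manifold of dimension
$n-1\geq4$. Then either the holonomy group of $M$ is virtually solvable, or a
finite cover of $M$ is a finite cover of one of the projective manifolds of
Theorem~\ref{intro:main}, for some surface $\Sigma$.
\end{thmintro}

Both cases occur for every $n$ (Section~\ref{sec:examples}).

When $n=4$, the manifold $S\Sigma\times S^0$ has two components, and so does
the complement of a convex plane curve. Our construction then gives the two
foliated structures of \cite{GW}, one with convex and one with concave leaves.
In this dimension we show that the condition on the flow lines is not needed.

\begin{thmintro}\label{intro:four}
Consider a projective structure on $S\Sigma$ for which each weakly stable leaf
develops onto a properly convex subset of a projective plane. Then its
holonomy factors through a Hitchin representation $\rho:\G\to\PSL_4(\RR)$, and
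it is isomorphic, leaf by leaf, to the properly convex foliated structure
associated to $\rho$ in \cite{GW}.
\end{thmintro}

\smallskip

Let us compare this with earlier work. Guichard and Wienhard \cite{GW2}, and
then M.~Kapovich, B.~Leeb and J.~Porti \cite{KLP}, constructed cocompact
domains of discontinuity for Anosov representations. In this way every Hitchin
component is a connected component of some deformation space of geometric
structures \cite{GW2}. The topology of the quotient manifolds is studied in
\cite{ADL,AMTW}. These results do not say by which geometric property one
recognizes the structures of that component. A.~Nolte and J.~M.~Riestenberg
\cite{NR} found such a property for flag structures when $n=3$, using concave
leaves, and they record the problem as open for $n\geq5$. For $n=4$, Nolte
\cite{Nolte} classified the foliations of the domain of discontinuity of a
representation which is already known to be Hitchin.

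Our manifolds are not quotients of domains in projective space. For odd
$n\geq5$ there is no cocompact domain of discontinuity there at all, by a
theorem of F.~Stecker \cite{Stecker}. In the Fuchsian case, a point of our
holonomy cover is a binary form \emph{together with a simple real root}, and
the developing map forgets the root. As in \cite{GW}, the link with the
Hitchin component is the characterization of Hitchin representations by convex
curves, due to F.~Labourie and Guichard (Theorem~\ref{thm:LG}).

Most of the work goes into Theorem~\ref{intro:class}. We first show that the
pairs of points on the deleted curves form a closed $3$-manifold. We then
study the action of its fundamental group on the space of leaves, and find
that the group is virtually solvable or acts as in a geodesic flow. This part
is in the spirit of the work of \'E.~Ghys \cite{Ghys84} and T.~Barbot
\cite{Barbot} on Anosov flows. Finally we show that the hyperplane of any leaf
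osculates the curve of any other leaf, so that the hyperplanes form a convex
curve in the dual space. This last step follows the strategy of \cite{GW}.

\smallskip

Some questions remain open. We do not classify the examples with solvable
holonomy, we do not treat split groups of other types, and we do not
characterize the structures of \cite{GW2}, which are different from ours.

\smallskip

{\bf Structure of the paper:} Section~\ref{sec:conventions} fixes notation and
Section~\ref{sec:structures} defines the moduli space. Examples are given in
Section~\ref{sec:examples}. In Section~\ref{sec:construction} we associate a
structure to each Hitchin representation. The converse, and with it
Theorems~\ref{intro:main} and~\ref{intro:class}, is proved in
Section~\ref{sec:converse}. Section~\ref{sec:four} treats the case $n=4$.
Appendix~\ref{sec:appendix} contains a lemma on convex curves and the results
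on group actions that we use.

\section{Conventions}\label{sec:conventions}

\begin{quote}
We fix notation and state what we need about Hitchin representations.
\end{quote}

\subsection{The Unit Tangent Bundle}
A hyperbolic metric on $\Sigma$ makes $\G$ a lattice in $\PSL_2(\RR)$ and
identifies its boundary $\partial\G$ with $\partial\HH^2$. The geodesic flow on
$S\HH^2$ is denoted by $\phi_r$, and $v^+,v^-\in\partial\G$ are the endpoints
of the orbit of $v$. The weakly stable leaves are the fibers of $v\mapsto v^+$.
The pairs $(\g^+,\g^-)$ of attracting and repelling fixed points of elements
$\g\neq1$ are dense in $\partial\G\times\partial\G$.

\subsection{Projective Geometry}
Throughout, $V=\RR^n$ and $k=n-2$. We use the same symbol for a subspace of $V$
and its projectivization, and we regard a hyperplane of $V$ also as a line in
$V^*$. Homology has coefficients in $\ZZ/2$ unless stated otherwise.

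A closed curve $S^1\to\PP(V)$ is \emph{convex} if its values at any $n$
distinct points span $V$. A continuous curve of full flags
$\xi=(\xi^1,\dots,\xi^{n-1})$ is \emph{Frenet} if, whenever
$m=m_1+\dots+m_l\leq n$ and the $t_i$ are distinct, the sum
$\sum\xi^{m_i}(t_i)$ is direct, and tends to $\xi^m(t)$ when all $t_i$ tend to
$t$. The dual of a Frenet curve is Frenet \cite[Th\'eor\`eme~5]{Guichard05}.

\subsection{The Hitchin Component}
A representation $\G\to\PSL_n(\RR)$ is \emph{Fuchsian} if it is a discrete
faithful representation into $\PSL_2(\RR)$ followed by an irreducible
representation. It is \emph{Hitchin} if it can be deformed to a Fuchsian one.
The Hitchin component $\mathcal T^n(\Sigma)$ is the space of Hitchin
representations modulo $\PGL_n(\RR)$.

\begin{thm}[Labourie \cite{Labourie}, Guichard \cite{Guichard08}]\label{thm:LG}
A representation $\rho:\G\to\PSL_n(\RR)$ is Hitchin if and only if there is a
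continuous equivariant convex curve $\partial\G\to\PP(V)$. In that case $\rho$
is faithful, the eigenvalues of $\rho(\g)$ have distinct moduli for $\g\neq1$,
and $\rho$ is Anosov with respect to a Borel subgroup. Its limit curve $\xi$
is Frenet and sends $\g^+$ to the attracting flag of $\rho(\g)$.
\end{thm}

The curve $\xi$ depends continuously on $\rho$ \cite[Theorem~5.14]{GW2}. The
criterion also applies to representations into $\PGL_n(\RR)$, since for even
$n$ an oriented closed convex curve determines an orientation of $V$. It may
be applied in $\PP(V^*)$, since duality preserves the Hitchin component.

\section{Geometric Structures}\label{sec:structures}

\begin{quote}
We define convex foliated structures and their moduli space, and we describe
them as open subsets of affine bundles.
\end{quote}

\subsection{Convex Foliated Projective Structures}
A projective structure on a connected manifold $M$ of dimension $n-1$ is given
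by a homomorphism $\hol:\pi_1(M)\to\PGL(V)$ and an equivariant local
homeomorphism $\dev:\widetilde M\to\PP(V)$. The map $\dev$ descends to the
\emph{holonomy cover} $M^h=\widetilde M/\ker\hol$. Foliations are topological.

\begin{defi}
A \emph{convex curve} in an affine space $A$ of dimension $k$ is a properly
embedded copy $c$ of $\RR$ that meets each affine hyperplane in at most $k$
points.

Let $n\geq5$. A codimension one foliation of $M$ is \emph{convex} if $\dev$
maps each leaf of its lift to $M^h$ homeomorphically onto a set $A-c$, where
$A$ is an affine chart of a projective hyperplane and $c\subset A$ is a convex
curve. The structure is \emph{convex foliated} if it admits a convex foliation.
\end{defi}

Let $M_n=S\Sigma\times S^{n-4}$. The quotient of $\pi_1(M_n)$ by its center is
$\G$, and this provides the marking: two structures on $M_n$ are
\emph{equivalent} if there is a projective isomorphism between them that
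induces an inner automorphism of $\G$. Let $\mathcal P_{cf}(M_n)$ be the set of
equivalence classes of convex foliated structures, with the quotient of the
compact-open topology on pairs $(\dev,\hol)$. The precise form of
Theorem~\ref{intro:main} is

\begin{thm}\label{thm:main}
Let $n\geq5$. The holonomy of a convex foliated structure on $M_n$ factors
through a Hitchin representation of $\G$, and
$\hol:\mathcal P_{cf}(M_n)\to\mathcal T^n(\Sigma)$ is a homeomorphism.
\end{thm}

\subsection{The Space of Leaves}\label{sec:leaves}
Consider first any foliation whose leaves develop into hyperplanes, and write
$\eta(t)$ for the hyperplane of a leaf $t$ of $M^h$ or $\widetilde M$. Let $B$
be an open Euclidean ball of a projective chart, contained in a foliation
chart. A plaque is closed in the foliation chart and open in its hyperplane.
So if it meets $B$, it contains the whole section of $B$ by that hyperplane.
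Hence
\begin{equation}\label{eq:ball}
\text{the hyperplanes of distinct plaques meeting $B$ are disjoint in $B$.}
\end{equation}
It follows that the space of leaves is a $1$-manifold, possibly non-Hausdorff,
on which $\eta$ is continuous and locally injective.

Now let $M$ be closed and the foliation convex. Then the space $L^h$ of leaves
of $M^h$ is Hausdorff. Indeed, suppose that $t_j$ tends to both $t$ and $t'$.
The leaves $t,t'$ develop onto dense open subsets of the same hyperplane, so
they contain points $x,x'$ with the same image $p$. Points $p_j\in\eta(t_j)$
tending to $p$ have preimages in the leaves $t_j$ that tend to $x$, and
preimages that tend to $x'$. As $\dev$ is injective on leaves, $x=x'$.

Let $L\simeq\RR$ be the universal cover of $L^h$ and $\hM=M^h\times_{L^h}L$.
This is a Galois cover of $M$. Its group $\Pi$ is finitely generated, and
$\hol$ factors through $\Pi$. For $t\in L$ we write the image of the leaf as
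$A_t-c_t$, with $A_t=\eta(t)-\eta_\infty(t)$, and we set
\[
\cA=\{(t,p)\mid t\in L,\ p\in A_t\},\qquad X=\{(t,p)\in\cA\mid p\in c_t\}.
\]

\begin{lem}\label{lem:bundle}
The space $\cA$ is an affine bundle over $L$, the subset $X$ is closed, and
$\hM$ is $\Pi$-equivariantly homeomorphic to $\cA-X$. Moreover
$\eta(t')\cap\eta(t'')\to\eta_\infty(t)$ when $t'\neq t''$ both tend to $t$.
\end{lem}

\begin{proof}
By invariance of domain, $\hM$ is an open subset of
$\{(t,p)\mid p\in\eta(t)\}$. So any limit of $\eta_\infty(t')$ is a hyperplane
of $\eta(t)$ that misses $A_t-c_t$. By \eqref{eq:ball} the same holds for any
limit of $\eta(t')\cap\eta(t'')$. The only such hyperplane is $\eta_\infty(t)$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{quote}
We give three homogeneous examples. The first is the model for
Section~\ref{sec:construction}; the other two explain the form of our
statements.
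\end{quote}

Let $A$ be the affine space of monic real polynomials of degree $k\geq3$, and
let $c$ be the convex curve $\{(x-s)^k\mid s\in\RR\}$. The group $P$ of maps
$x\mapsto ax+b$, $a>0$, acts on $A$ by $q(x)\mapsto a^kq((x-b)/a)$. Each orbit
in $A-c$ contains exactly one polynomial $x^k+a_2x^{k-2}+\dots+a_k$ with
$\sum a_i^2=1$, and $A-c\simeq P\times S^{n-4}$ as a $P$-space.

\subsection{The Fuchsian Example}
View $V$ as the space of binary forms of degree $n-1$. Let $\Omega$ be the set
of pairs $(t,[f])$ where $t$ is a simple real root of $f$ and the other $k$
roots are not all equal. The map $(t,[f])\mapsto[f]$ is a local diffeomorphism
to $\PP(V)$. The fiber of $\Omega$ over $t=\infty$ is $A-c$, so
$\Omega\simeq\PSL_2(\RR)\times S^{n-4}$. Hence $\Omega/\G$ is a convex foliated
structure on $M_n$.

\subsection{A Solvable Example}
The group $\mathrm{Sol}$ of pairs $(x\mapsto ax+b,\ y\mapsto a^{-1}y+b')$ acts
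affinely, freely, properly and cocompactly on $(A-c)\times\RR$. The quotient by
a lattice is a closed convex foliated manifold with solvable holonomy.

\subsection{A Nonconvex Example}
Let $n\geq6$ and $V=\mathrm{Sym}^4\RR^2\oplus\RR^{n-5}$, with the trivial
action on the second summand. Consider the pairs $(t,[f,w])$ where $t$ is a
simple real root of $f$, and remove those with $w=0$ and $f$ having a triple
root. Over $t=\infty$ the group $P$ multiplies $w$ by $a$, and as above the
quotient by $\G$ is $M_n$. The leaves are complements of twisted cubics in
$\RR^k$ and the holonomy is reducible. So the convexity of the curves cannot be
dropped from Theorem~\ref{intro:main}.

\section{From Hitchin Representations to Convex Foliated
Structures}\label{sec:construction}

\begin{quote}
We express the Fuchsian example in terms of its Frenet curve, and so extend it
to every Hitchin representation.
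\end{quote}

Let $\rho$ be Hitchin with Frenet curve $\xi$. For $t\neq s$ in $\partial\G$
put
\[
A^\rho_t=\xi^{n-1}(t)-\xi^{n-2}(t),\qquad
\sigma_\rho(t,s)=\xi^{n-1}(t)\cap\xi^2(s)\in A^\rho_t .
\]
Let $c^\rho_t$ be the image of $\sigma_\rho(t,\cdot)$, and
$\Omega_\rho=\{(t,p)\mid t\in\partial\G,\ p\in A_t^\rho-c_t^\rho\}$.

\begin{thm}\label{thm:construction}
Let $n\geq5$. There is a $\G$-equivariant homeomorphism
$S\HH^2\times S^{n-4}\to\Omega_\rho$ over $\partial\G$, which can be chosen to
depend continuously on $\rho$ near any given representation. The map
$(t,p)\mapsto p$ is the developing map of a convex foliated structure on
$\Omega_\rho/\G\simeq M_n$ with holonomy $\rho$.
\end{thm}

\begin{proof}
By duality, $\xi^{n-1}(t')\cap\xi^{n-1}(t'')$ tends to $\xi^{n-2}(t)$ when
$t'\neq t''$ tend to $t$. So $(t,p)\mapsto p$ is locally injective on the
manifold $\{(t,p)\mid p\in A_t^\rho\}$, hence a local homeomorphism.

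The projection of a Frenet curve from one of its points is Frenet, directly
from the definition. Apply this to the dual of $\xi$ and dualize again. We find
that $\sigma_\rho(t,\cdot)$ extends to a Frenet curve in $\xi^{n-1}(t)$ whose
flag at $t$ is $(\xi^1(t),\dots,\xi^{n-2}(t))$. In particular $c_t^\rho$ is a
convex curve in $A_t^\rho$. Moreover
$s\mapsto\xi^{n-3}(t)+\sigma_\rho(t,s)$ extends, with value $\xi^{n-2}(t)$ at
$t$, to a continuous injection of $\partial\G$ into the circle
$\PP(\xi^{n-1}(t)/\xi^{n-3}(t))$, which must be a homeomorphism. Therefore each
$p\in A^\rho_t$ can be written in a unique way as
\[
p=\sigma_\rho(t,s)+u,\qquad s\neq t,\quad
u\in E_t:=\Hom\big(\xi^{n-1}(t)/\xi^{n-2}(t),\,\xi^{n-3}(t)\big),
\]
and $p\notin c_t^\rho$ exactly when $u\neq0$.

The spaces $E_{v^+}$ form a vector bundle $E$ of rank $n-3$ over $S\Sigma$.
Choose a Euclidean metric $|\cdot|_v$ on it. By the Anosov property,
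$|u|_{\phi_rv}\leq Ce^{-ar}|u|_v$ for $r\geq0$, with $a>0$. For $T$ large, the
metric
\[
\|u\|_v^2=\int_0^T|u|^2_{\phi_rv}\,dr
\]
is therefore such that $r\mapsto\|u\|_{\phi_rv}$ decreases strictly from
$\infty$ to $0$ when $u\neq0$. Hence
\[
(v,u)\longmapsto\big(v^+,\ \sigma_\rho(v^+,v^-)+u\big)
\]
is an equivariant continuous bijection, and so a homeomorphism, from the unit
sphere bundle of $E$ over $S\HH^2$ onto $\Omega_\rho$.

If $\rho$ is Fuchsian, $E$ is homogeneous under $\PSL_2(\RR)$, hence trivial
over $S\Sigma$. Since $E$ varies continuously with $\rho$, it is trivial for all
Hitchin representations. Near a given representation we can use the same $T$
and a continuous family of orthonormal frames. Finally, $\Omega_\rho$ is the
holonomy cover because $\rho$ is faithful.
\end{proof}

\section{From Convex Foliated Structures to Hitchin
Representations}\label{sec:converse}

Let $M$ be a closed connected manifold of dimension $n-1\geq4$ with a
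projective structure and a convex foliation. We keep the notation of
Section~\ref{sec:leaves}. The following statement implies
Theorem~\ref{intro:class}.

\begin{thm}\label{thm:converse}
Suppose that $\Pi$ is not virtually solvable. After replacing $\Pi$ by a
subgroup of finite index, there is a closed surface group $\G<\PSL_2(\RR)$ such
that
\begin{enumerate}
\item $L$ is the universal cover of $\partial\G$, and $\Pi$ is a subgroup of
finite index in the group of lifts of elements of $\G$, mapping onto $\G$;
\item $\hol$ factors through a Hitchin representation $\rho$ of $\G$;
\item $\hM$, with its developing map, is the pull-back of $\Omega_\rho$ by
$L\to\partial\G$.
\end{enumerate}
\end{thm}

We fix an affine trivialization $\cA=L\times\RR^k$. For $g\in\Pi$ let $D(g,t)$
be the linear part of $g:A_t\to A_{gt}$, and $J(g,t)=\log|\det D(g,t)|$.
``Bounded'' means relatively compact.

\subsection{The Action on the Affine Bundle}

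\begin{lem}\label{lem:dichotomy}
Let $g_j\in\Pi$ be distinct, and suppose that $y_j=(t_j,p_j)\to y$ and
$g_jy_j\to y'$ in $\cA$. Then, along a subsequence, either $D(g_j,t_j)\to0$ and
$y'\in X$, or $D(g_j,t_j)^{-1}\to0$ and $y\in X$.
\end{lem}

\begin{proof}
Write $y=(t,p)$ and $y'=(t',p')$. Along a subsequence, the graphs of the maps
$g_j|_{A_{t_j}}$ converge to an affine subspace $R\subset A_t\times A_{t'}$ of
dimension $k$ through $(p,p')$. Since $\Pi$ acts properly on $\cA-X$,
\[
R\subset(c_t\times A_{t'})\cup(A_t\times c_{t'}).
\]
If neither projection of $R$ were a point, $R$ would contain a line on which
both projections are injective. This is impossible, because a line meets a
convex curve in a finite set. So $R=A_t\times\{p'\}$ with $p'\in c_{t'}$, or
$R=\{p\}\times A_{t'}$ with $p\in c_t$.
\end{proof}

\begin{cor}\label{cor:finite}
Let $\cK\subset\cA$ be compact and $\varepsilon>0$. For all $g$ outside a finite
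subset of $\Pi$, and all $(t,p)\in\cK\cap g^{-1}\cK$, one of $D(g,t)^{\pm1}$ has
norm less than $\varepsilon$. In particular, among such pairs $(g,t)$, a bound
on $|J(g,t)|$ leaves finitely many choices for $g$, and $D(g,t)\to0$ when
$J(g,t)\to-\infty$.\qed
\end{cor}

\subsection{Continuity of $c_t$}
The first step resembles D.~Fried's treatment of similarity manifolds
\cite{Fried}.

\begin{lem}\label{lem:lsc}
If $p\in c_t$ and $t_j\to t$, there are points $p_j\in c_{t_j}$ tending to $p$.
\end{lem}

\begin{proof}
Choose a continuous $\Pi$-invariant family of Euclidean norms $|\cdot|_x$,
$x\in\hM$, on the vector spaces of the fibers of $\cA$. We claim that
$|\cdot|_x\to\infty$, uniformly on the unit sphere of $\RR^k$, when $x$ tends
to a point of $X$. Indeed, if $x_j$ tends to a point of $X$, we can extract a
subsequence and find distinct $g_j$ such that $g_jx_j$ converges in $\hM$. We
are then in the second case of Lemma~\ref{lem:dichotomy}, which gives the
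claim.

So for each $x\in\hM$ there is $x'$ in the same leaf with
$|\cdot|_{x'}>2|\cdot|_x$. This condition is open and $M$ is compact, so we can
require $|x'-x|_x\leq C$ for a uniform $C$. Iterating, we get a sequence which
converges in the affine fiber and along which the norms blow up. Its limit lies
in $X$. Thus every $x\in\hM$ is at $|\cdot|_x$-distance at most $2C$ from the
curve in its fiber. Apply this to points $x_j\in\hM$ over $t_j$ that tend to
$(t,p)$, and use the claim again.
\end{proof}

\begin{prop}\label{prop:product}
The map $X\to L$ is a trivial bundle with fiber $\RR$.
\end{prop}

\begin{proof}
Fix $(t,p)\in X$ and a parametrization $c:\RR\to c_t$ with $c(0)=p$. Extend
$c^{-1}$ to a continuous function $r:\RR^k\to\RR$. Let $T=k+2$, and let $B$ be a
closed ball containing $c([-T,T])$ in its interior. Since $X$ is closed,
$|y-c(r(y))|$ is uniformly small on $c_{t'}\cap B$ for $t'$ close to $t$.
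Recall that an affine function with $k$ zeros on a convex curve changes sign at
each of them (Section~\ref{sec:duality}).

By Lemma~\ref{lem:lsc}, $c_{t'}$ has a point close to $p$. Follow each of the
two halves of $c_{t'}$ from this point until it first meets $\partial B$; there
$|r|>T$. Suppose that $r>T$ for both halves. Then each half passes close to
$c(\frac32),c(\frac52),\dots,c(k+\frac32)$ in this order, and so meets the
hyperplane through $c(2),\dots,c(k+1)$ at least $k$ times. This contradicts the
convexity of $c_{t'}$. In the same way $r<-T$ cannot hold for both halves. So
$c_{t'}\cap B$ contains an arc along which $r$ goes from $-T$ to $T$.

For $|u|\leq\frac12$ let $H_u$ be the hyperplane through
$c(u),c(2),\dots,c(k)$. For $t'$ close to $t$ and all such $u$, our arc meets
$H_u$ at a point where $|r|<1$, and at a point where $|r-i|<\frac12$ for each
$i=2,\dots,k$. By convexity $c_{t'}$ has no other point on $H_u$. The first
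point $y(t',u)$ is thus unique, and it is continuous in $(t',u)$ because $X$ is
closed. The hyperplanes $H_u$ cover a neighborhood of $p$ and meet each other
only along the span of $c(2),\dots,c(k)$, which misses $c([-1,1])$. Hence
$(t',u)\mapsto(t',y(t',u))$ is a product chart of $X$ around $(t,p)$.

So $X\to L$ is a topological submersion whose fibers are lines. It is then a
trivial bundle: patch the length elements $|du|$ by a partition of unity, rescale
them so that the fibers are complete, and measure length from a section.
\end{proof}

\subsection{The Manifold of Arcs}
Replacing $\Pi$ by a subgroup of index at most four, we assume that it preserves
orientations of $L$ and of the fibers of $X$. Let $\hN$ be the space of
nondegenerate compact arcs in the curves $c_t$. By
Proposition~\ref{prop:product}, $\hN\simeq L\times\RR^2$.

\begin{prop}\label{prop:closed}
The group $\Pi$ acts freely and properly on $\hN$, and $N=\hN/\Pi$ is a closed
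aspherical $3$-manifold. The space $\hM$ has the homology of $S^{k-2}$.
\end{prop}

\begin{proof}
If distinct elements $g_j$ sent a convergent sequence of pairs of distinct
points to another such sequence, neither case of Lemma~\ref{lem:dichotomy}
could hold. So the action is proper. An element fixing an arc of $c_t$ then has
finite order. It preserves the orientation of $c_t$, so it is trivial on $c_t$,
hence on $A_t$. As $\Pi$ acts freely on $\hM$, it is the identity.

Since $X\simeq\RR^2$ is closed in $\cA\simeq\RR^{k+1}$, Alexander duality
$H_i(\cA,\cA-X)\simeq H_c^{k+1-i}(X)$ gives the homology of $\hM$. In the
spectral sequence $H_a(\Pi;H_b(\hM))\Rightarrow H_{a+b}(M)$, the nonzero terms
have $a\leq3$ and $b\in\{0,k-2\}$. As $H_{k+1}(M)\neq0$, we get
$H_3(N)=H_3(\Pi)\neq0$. So $N$ is closed.
\end{proof}

\begin{cor}\label{cor:stab}
The stabilizer in $\Pi$ of a point of $L$ is solvable.
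\end{cor}

\begin{proof}
Each of its nontrivial elements fixes at most one point of the corresponding
curve. Apply Fact~\ref{fact:solodov}.
\end{proof}

\begin{lem}\label{lem:scales}
There are a compact set $\cK\subset X$ and $\ell>0$ such that, for each
$y=(t,p)\in X$ and each $a\in\RR$, some $g\in\Pi$ satisfies $gy\in\cK$ and
$|J(g,t)-a|\leq\ell$.
\end{lem}

\begin{proof}
Let $\cK$ be the union of a compact family of arcs whose translates cover
$\hN$. The convex hulls of these arcs have volume bounded above and below. The
convex hull of $c_t$ is unbounded and has nonempty interior, so it has infinite
volume. By continuity, some arc of $c_t$ containing $p$ has a convex hull of
volume $e^{-a}$. Choose $g$ sending this arc into the compact family.
\end{proof}

The next lemma averages over these scales, much as S.~Adams \cite{Adams}
averages along geodesic rays.

\begin{lem}\label{lem:amenable}
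There are probability measures $\mu_{t,R}$ on $\Pi$, defined for large $R$ and
Borel in $t\in L$, such that $\|\mu_{ht,R}-h_*\mu_{t,R}\|_1\to0$ as
$R\to\infty$, for all $h\in\Pi$ and $t\in L$.
\end{lem}

\begin{proof}
Let $\psi:\cA\to[0,1]$ be continuous, compactly supported, and equal to $1$ on
$\cK$. For $y=(t,p)\in X$ put $m_{y,R}(g)=\psi(gy)$ if $-R\leq J(g,t)\leq0$, and
$m_{y,R}(g)=0$ otherwise. By Lemma~\ref{lem:scales}, the total mass of
$m_{y,R}$ grows at least linearly in $R$. By Corollary~\ref{cor:finite},
applied to quotients $g'g^{-1}$, only boundedly many $g$ with $\psi(gy)\neq0$
have $J(g,t)$ in a given interval of length one. It follows that
$\sum_g|m_{hy,R}(g)-m_{y,R}(gh)|$ is bounded in $R$.

Let $y'$ be another point of $X$ over $t$. Among the $g$ for which $\psi(gy)$ or
$\psi(gy')$ is nonzero, $D(g,t)\to0$ as $J(g,t)\to-\infty$, and so
$\psi(gy)-\psi(gy')\to0$. Hence $\|m_{y,R}-m_{y',R}\|_1=o(R)$. Now choose a
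section $y(t)$ of $X$, and normalize $g\mapsto m_{y(t),R}(g^{-1})$ to get
$\mu_{t,R}$.
\end{proof}

\subsection{The Action on the Space of Leaves}\label{sec:action}
From now on $\Pi$ is not virtually solvable. Being finitely generated, it has a
minimal nonempty closed invariant set $\Lambda\subset L$. By
Corollary~\ref{cor:stab}, it does not act on $\Lambda$ through a solvable
group. So $\Lambda$ is not discrete; it is perfect and unbounded in both
directions. Collapsing its gaps gives a monotone equivariant map
$\theta:L\to L'$ onto a line on which $\Pi$ acts minimally. We write
$\theta^{-1}(y)=[u_-(y),u_+(y)]$.

By Fact~\ref{fact:malyutin}, either the action on $L'$ is proximal, or it is
\emph{periodic}, that is, it commutes with a homeomorphism $z>\mathrm{id}$ and
is proximal on the circle $L'/z$. Call an interval $[y,y']\subset L'$, $y<y'$,
\emph{short} if we are in the first case or if $y'<zy$. A \emph{portion} is a
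set $\Lambda\cap\theta^{-1}(I)$ with $I$ short. Any short interval can be mapped
by $\Pi$ into any other, and each nonempty open subset of $\Lambda$ contains a
portion.

The next lemma uses only these properties and the fact that $\eta$ is
continuous, equivariant and locally injective.

\begin{lem}\label{lem:portion}
\begin{enumerate}
\item The map $\eta$ is injective on $\theta^{-1}(I)$ for each short $I$.
\item The images under $\eta$ of all portions span the same subspace
$U\subset V^*$.
\item Suppose that $\eta(g_jt)\to\eta(u)$ for all $t$ in a portion. Then every
limit $f$ of $\hol(g_j)$ in $\PP(\End\,V^*)$ or $\PP(\End\,U)$ satisfies
$f(U)\subset\eta(u)$. Along a subsequence, $\eta(g_jt)\to\eta(u)$ for all $t$
in a dense subset of $\Lambda$.
\item In the periodic case, $z$ lifts to a homeomorphism of $\Lambda$, and
$\eta$ induces an embedding of $\Lambda/z$.
\end{enumerate}
\end{lem}

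\begin{proof}
For (1), map $\theta^{-1}(I)$ into an interval on which $\eta$ is injective. For
(2), all the spans have the same dimension. So nested portions have the same
span, and we conclude by connectedness of $L'$.

In (3), each $\eta(t)$ with $t$ in the portion is either killed by $f$ or sent
to $\eta(u)$. So $f(U)\subset\eta(u)$. If $f$ is a limit in $\PP(\End\,U)$, the
set of $t\in\Lambda$ with $f(\eta(t))\neq0$ is dense by (2).

For (4), suppose first that $y$ and $zy$ have single preimages $u$ and $u'$.
Choose $g_j$ contracting a short interval $I$ to $y$. It contracts $zI$ to
$zy$, so $\eta(u)=\eta(u')$ by (3). This applies to all but countably many $y$.
Taking one-sided limits gives $\eta(u_\pm(zy))=\eta(u_\pm(y))$ for all $y$. By
(1), $z$ then preserves the set of images of gaps, so it lifts to $\Lambda$.
Again by (1), $\eta$ is injective on the compact space $\Lambda/z$.
\end{proof}

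\begin{lem}
The action on $L'$ is periodic.
\end{lem}

\begin{proof}
Suppose that it is proximal, so that $\eta$ is injective. We first show that
$\eta|_\Lambda$ is an embedding. Let $\Lambda_\infty$ be the set of
$u\in\Lambda$ such that $\eta(t_j)\to\eta(u)$ for some sequence
$t_j\to\pm\infty$ in $\Lambda$. It is closed and invariant, so it is enough to
find one point of $\Lambda$ outside it.

By \eqref{eq:ball}, for some open interval of $L$ there is a projective line
that meets the corresponding hyperplanes $\eta(t)$ in single, pairwise distinct
points. By proximality this holds for every compact interval $I\subset L$.
Restrict linear forms to that line. For $I$ large this gives a surjective linear
map $\varphi_I:U\to\RR^2$ such that $[\varphi_I\circ\eta]$ is defined and
cyclically monotone on $I\cap\Lambda$. Normalize $\varphi_I$ to be an isometry on
the orthogonal complement of its kernel, and let $I$ exhaust $L$. We obtain a
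surjective limit $\varphi$. The map $[\varphi\circ\eta]$ is weakly cyclically
monotone where it is defined. By Lemma~\ref{lem:portion}(2), it is defined on a
dense open subset of $\Lambda$ and is constant on no portion. Choose
$t_1<u<t_2$ where it takes three distinct values. Its values outside
$[t_1,t_2]$ lie in a closed arc that misses its value at $u$. So
$u\notin\Lambda_\infty$.

Now let $g$ act nontrivially on $L'$ with a fixed point. The set of points moved
by $g$ has a component with a finite end. So, up to inverting $g$, the powers
$g^j$ converge on some portion to a point $u\in\Lambda$. By
Lemma~\ref{lem:portion}(3) and the first step, a subsequence converges to $u$ on
a dense subset of $\Lambda$. Hence $g$ has only one fixed point in $L'$. By
Fact~\ref{fact:solodov}, $\Pi$ acts on $L'$, and so on $\Lambda$, through a
solvable group. This is a contradiction.
\end{proof}

\begin{lem}
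The image $\G$ of $\Pi$ in $\mathrm{Homeo}(L'/z)$ is conjugate to a lattice in
$\PSL_2(\RR)$.
\end{lem}

\begin{proof}
We check the hypothesis of Fact~\ref{fact:convergence}. Let $(\g_j)$ be a
sequence in $\G$. If it and its inverse are equicontinuous, a subsequence
converges to a homeomorphism. Otherwise, after extracting and possibly passing
to inverses, $\g_j$ contracts some arc to a point $a$. This point has at most
two preimages in $\Lambda/z$. By monotonicity, after extracting again and
keeping one half of the arc, the corresponding portion converges to one of them.
By Lemma~\ref{lem:portion}(3) and (4), a subsequence of $\g_j$ converges to $a$
on a dense subset of the circle. Fix $x\neq a$ and assume $\g_j^{-1}x\to b$.
Consider a closed arc that avoids $b$ and has its endpoints in the dense subset.
Its images eventually avoid $x$ and their endpoints tend to $a$. So $\g_j\to a$
locally uniformly outside $b$, and then $\g_j^{-1}\to b$ locally uniformly
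outside $a$.

We may thus assume $\G<\PSL_2(\RR)$. As $\G$ acts minimally and proximally, it
is Zariski dense, hence discrete or dense. Suppose that it is dense. The image
$\Pi'$ of $\Pi$ in $\mathrm{Homeo}(L')$ lies in the universal cover $G$ of
$\PSL_2(\RR)$. An orbit map $G\to L'$ followed by $u_-$ is Borel and
equivariant. Pushing the measures of Lemma~\ref{lem:amenable} to $\Pi'$, we see
that Fact~\ref{fact:zimmer} applies. So the Lie algebra of the closure of $\Pi'$
is solvable. It is also normalized by $\G$, so it is zero and $\Pi'$ is discrete.
Now take nontrivial $\g_j\to1$ in $\G$. Commutators in $G$ depend only on the
images in $\PSL_2(\RR)$. So the commutators of lifts of $\g_j$ with generators
of $\Pi'$ tend to $1$, and are eventually trivial. Then $\g_j$ centralizes $\G$,
which is absurd.

So $\G$ is discrete. It is finitely generated and its limit set is the whole
circle, so it is a lattice.
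\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}(1)]
Passing to a subgroup of finite index, we assume that $\G$ is torsion free. Let
$Z$ be the kernel of $\Pi\to\G$ and $Z'\subset Z$ the kernel of the action on
$L'$. The group $Z'$ fixes each $t\in\Lambda$. So it is solvable and acts freely
and properly on the plane of arcs of $c_t$, preserving the orientation. Thus
$Z'$ is trivial, $\ZZ$ or $\ZZ^2$. Since $Z/Z'\subset\langle z\rangle$, the
group $Z$ is poly-$\ZZ$, of some Hirsch length $d$, and its top homology is
$H_d(Z)=\ZZ/2$.

If $\G$ were free, of rank $r\geq2$, the Hochschild--Serre spectral sequence
would show that the top nonzero homology group of $\Pi$ is $(\ZZ/2)^r$. But that
group is $H_3(N)=\ZZ/2$. So $\G$ is a closed surface group, and the same
spectral sequence gives $d+2=3$, that is $Z\simeq\ZZ$. If $Z'$ were nontrivial,
it would equal $Z$, and the action of $\G$ would lift to $L'$. This is
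impossible since its Euler number is nonzero. So $\Pi$ acts faithfully on $L'$,
as a subgroup of finite index in the group of all lifts.

It remains to see that $\theta$ is injective. Let $y\in L'$. As $\G$ is
cocompact, there are $g_j\in\Pi$ and $a\in L'$ such that $g_j^{-1}y\to a$ and
$g_j\to y$ uniformly near $a$. Portions slightly to the left of $a$ converge to
$u_-(y)$, and portions slightly to the right converge to $u_+(y)$. By
Lemma~\ref{lem:portion}(3), $\eta(u_-(y))=\eta(u_+(y))$, and by
Lemma~\ref{lem:portion}(1), $u_-(y)=u_+(y)$.
\end{proof}

We write $\bar t\in\partial\G$ and $\bar g\in\G$ for the images of $t\in L$ and
$g\in\Pi$. By Lemma~\ref{lem:portion}(4), $\eta$ factors through an embedding of
$\partial\G$. We will often use the following remark.
\begin{equation}\label{eq:lift}
\begin{gathered}
\text{If $I\subset L$ is compact, each element of $\G$ has only}\\
\text{finitely many lifts $g\in\Pi$ with $gI\cap I\neq\emptyset$.}
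\end{gathered}
\end{equation}

\subsection{Parametrizing the Curves}
Take $\cK$ and $\ell$ from Lemma~\ref{lem:scales} and fix a large $R$. A
\emph{chain} for $y=(t,p)\in X$ is a sequence $(g_i)_{i\in\ZZ}$ in $\Pi$ with
\[
g_iy\in\cK,\qquad |J(g_i,t)+iR|\leq\ell .
\]
Every $y$ has a chain. By Corollary~\ref{cor:finite}, the steps
$g_{i+1}g_i^{-1}$ lie in a fixed finite set and, $R$ being large,
\begin{equation}\label{eq:contract}
\|D(g_{i+1}g_i^{-1},g_it)\|\leq\tfrac12 .
\end{equation}
In particular $g_i(t,p')$ stays bounded as $i\to+\infty$, for every $p'\in A_t$.

\begin{prop}\label{prop:sigma}
There is an equivariant homeomorphism $(t,s)\mapsto(t,\sigma(t,s))$ from
$\{(t,s)\in L\times\partial\G\mid s\neq\bar t\,\}$ onto $X$ with the following
property. For every chain $(g_i)$ for $(t,\sigma(t,s))$, the sequence
$\bar g_i^{-1}$ is a quasi-geodesic in $\G$ going from $s$ to $\bar t$.
\end{prop}

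\begin{proof}
Let $I\subset L$ be a compact interval containing the projection of $\cK$ and a
fundamental domain for $Z$. Let $(g_i)$ be a chain for $y=(t,p)$, and write
$\bar g_j\bar g_i^{-1}$ as a word of length $m$ in generators of $\G$. Lift the
letters one after the other so that the successive images of $g_it$ stay in $I$.
By \eqref{eq:lift}, this writes $g_jg_i^{-1}$ as a product of $m+1$ elements of
a fixed finite set, each applied at a point of $I$. Hence
\[
R\,|j-i|-2\ell\leq|J(g_jg_i^{-1},g_it)|\leq C(m+1).
\]
So $\bar g_i^{-1}$ is a quasi-geodesic with uniform constants. Let $e^\pm(y)$ be
its endpoints at $\pm\infty$. By Corollary~\ref{cor:finite}, they do not depend
on the chain and are equivariant. They are continuous, because chains for points
$y_m\to y$ converge termwise, after extraction, to a chain for $y$.

If $p'\in c_t$, then $g_i(t,p')$ is bounded as $i\to+\infty$. So
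Corollary~\ref{cor:finite} shows that $e^+(y)$ depends only on $t$. The
resulting equivariant map $e^+:L\to\partial\G$ is not constant, and by
minimality it is constant on no interval. Let $t$ be an attracting fixed point
of $g\in\Pi$. Choose $t'$ close to $t$ with $e^+(t')\neq\bar g^-$. Then
$e^+(t)=\lim\bar g^{\,j}e^+(t')=\bar t$. By density, $e^+(t)=\bar t$ for all $t$.

The map $y\mapsto(t,e^-(y))$ is proper. Indeed, if $(t,e^-(y))$ stays in a
compact set, then some $\bar g_i$ lies in a fixed finite set. By
\eqref{eq:lift} so does $g_i$, and $y\in g_i^{-1}\cK$. The map is also
injective. Indeed, if $e^-(t,p)=e^-(t,p')$, then by \eqref{eq:lift} each $g_i$
differs on the left from a term of a chain for $(t,p')$ by an element of a
finite set. So $g_i(t,p)$ and $g_i(t,p')$ are both bounded as $i\to-\infty$,
and \eqref{eq:contract} gives $p=p'$. A proper continuous injection between
connected surfaces is a homeomorphism. Its inverse defines $\sigma$.
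\end{proof}

\subsection{Convexity of $\eta$}

\begin{lem}\label{lem:rankone}
Let $(g_i)$ be a chain for $(t,\sigma(t,s))$. As $i\to-\infty$, every limit $f$
of $\hol(g_i^{-1})$ in $\PP(\End\,V^*)$ has image $\eta(s)$.
\end{lem}

\begin{proof}
Denote again by $s$ its lift to the interval $(t,zt)$, so that $g_is$ is
bounded. The ray $\bar g_i^{-1}$, $i\to-\infty$, has the same endpoint as the
positive half of a chain for a point of $X$ over $s$. By \eqref{eq:lift} and
\eqref{eq:contract}, $g_i(s,p)$ is therefore bounded as $i\to-\infty$, for every
$p\in A_s$.

Pass to a subsequence along which $g_is\to s'$ and $\bar g_i^{-1}$ contracts an
arc to $\bar s$. By Lemma~\ref{lem:portion}(3), $f(U)\subset\eta(s)$. Represent
$\hol(g_i)$ by matrices $G_i$ such that $\alpha\circ G_i\to f(\alpha)$ for all
$\alpha\in V^*$. Choose linear forms $\beta_i\to\beta$ such that $\beta_i$
vanishes on $\eta_\infty(g_is)$ and $\beta$ does not vanish on $A_{s'}$. By
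Lemma~\ref{lem:bundle}, $\beta\in U$.

Let $w\in V$ represent a point $p\in A_s$. Then
$\beta_i(G_iw)\to f(\beta)(w)=0$. For any $\alpha\in V^*$, the ratio
$\alpha(G_iw)/\beta_i(G_iw)$ is bounded, because $g_i(s,p)$ is bounded in $\cA$.
So $f(\alpha)(w)=0$. Thus $f(\alpha)$ vanishes on $A_s$, which means
$f(\alpha)\in\eta(s)$.
\end{proof}

\begin{lem}\label{lem:osculate}
For $s\neq\bar t$, the hyperplane $\eta(s)\cap\eta(t)$ of $\eta(t)$ is a limit
of hyperplanes spanned by $k$ points of $c_t$ that tend to $\sigma(t,s)$.
\end{lem}

\begin{proof}
Let $(g_i)$ be a chain for $(t,\sigma(t,s))$. Let $i\to-\infty$ along a
subsequence such that $g_it\to t'$ and $\hol(g_i^{-1})\to f$. The linear forms
that vanish at $k$ distinct points of $c_{t'}$ span $V^*$, since the facets of a
simplex inscribed in $c_{t'}$ span subspaces with trivial intersection. Choose
such a form $\alpha$ with $f(\alpha)\neq0$. By Lemma~\ref{lem:lsc} there are
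$k$-tuples in $c_{g_it}$ converging to the chosen $k$ points, and forms
$\alpha_i\to\alpha$ vanishing on them. By \eqref{eq:contract}, the images of
these tuples under $g_i^{-1}$ tend to $\sigma(t,s)$. The forms
$\alpha_i\circ\hol(g_i)$ vanish on these images, and by Lemma~\ref{lem:rankone}
they converge projectively to $\eta(s)$. Since $\eta(s)\neq\eta(t)$, the lemma
follows by restriction to $\eta(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}(2) and (3)]
Let $\bar t,s_0,\dots,s_k$ be $n$ distinct points of $\partial\G$. By
Lemmas~\ref{lem:osculate} and~\ref{lem:dual}, the hyperplanes
$\eta(s_i)\cap\eta(t)$ of $\eta(t)$ have no common point. So
$\eta:\partial\G\to\PP(V^*)$ is a convex curve. The holonomy of $Z$ fixes this
curve pointwise, so it is trivial. Hence $\hol$ factors through a representation
$\rho$ of $\G$, which is Hitchin by Theorem~\ref{thm:LG}.

Let $\xi$ be its Frenet curve. Lemma~\ref{lem:portion}(3), applied to the powers
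of an element $\g$, gives $\eta(\g^+)=\xi^{n-1}(\g^+)$. So $\eta=\xi^{n-1}$, and
$\eta_\infty=\xi^{n-2}$ by Lemma~\ref{lem:bundle}. If $(\bar t,s)=(\g^+,\g^-)$,
then $\sigma(t,s)$ and $\sigma_\rho(\bar t,s)$ are both equal to the unique
fixed point of $\rho(\g)$ in $A_t$. By density they agree everywhere, and
$c_t=c^\rho_{\bar t}$ for all $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Consider a convex foliated structure on $M=M_n$, and let $\G=\pi_1(\Sigma)$
again. The group $\Pi$ is not virtually solvable. Otherwise the image of
$\pi_1(\hM)$ in $\G$ would be a nontrivial normal subgroup. Such a subgroup maps
onto $(\ZZ/2)^2$, whereas $\dim H_1(\hM)\leq1$ by Proposition~\ref{prop:closed}.

So Theorem~\ref{thm:converse} gives a Hitchin representation $\rho_0$ of a
surface group $\G_0$ whose image has finite index in the holonomy group.
Moreover $M^h$ is the pull-back of $\Omega_{\rho_0}$ by a covering
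$L^h\to\partial\G_0$. The whole holonomy group acts faithfully on the convex
curve $\eta(L)\simeq\partial\G_0$. The center of $\pi_1(M)$ commutes with the
action of $\G_0$, so it acts trivially, and $\hol$ factors through a
representation $\rho$ of $\G$. The kernel of $\rho$ is the image of
$\pi_1(M^h)$, which is abelian by Theorem~\ref{thm:construction}. An abelian
normal subgroup of $\G$ is trivial, so $\G_0$ is identified with a subgroup of
finite index in $\G$. The curve $\eta$ sends each $\g^+$ to the attracting line
of $\rho(\g)$ in $V^*$, since this holds for a power of $\g$. So it is
$\G$-equivariant, $\rho$ is Hitchin, and $\Omega_\rho=\Omega_{\rho_0}$.

The projective covering $M\to\Omega_\rho/\G$ has some finite degree $d$ and is
pulled back from $\partial\G$. So $M\simeq T\times S^{n-4}$, where $T$ is a
fiberwise $d$-fold cover of $S\Sigma$. The torsion subgroup of $H_1(M;\ZZ)$ then
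has order $(2g-2)/d$. As $M=M_n$, we get $d=1$.

Thus every convex foliated structure on $M_n$ is equivalent to the structure
$\Omega_\rho/\G$ determined by its holonomy. By Theorem~\ref{thm:construction},
the continuous map $\hol:\mathcal P_{cf}(M_n)\to\mathcal T^n(\Sigma)$ is
bijective and its inverse is continuous.\qed

\section{The Three-Dimensional Case}\label{sec:four}

\begin{quote}
We prove Theorem~\ref{intro:four}. The Hilbert metrics of the leaves take the
place of the flow lines used in \cite{GW}.
\end{quote}

Now $n=4$, $M=S\Sigma$, $\Pi=\pi_1(M)$, and $L$ is the universal cover of
$\partial\G$. The weakly stable leaf $F_t\subset\widetilde M$ is identified with
$\HH^2$ by the base point map. It develops onto a properly convex open set
$C_t\subset\eta(t)$. By \eqref{eq:ball}, Lemma~\ref{lem:portion} applies with
$\Lambda=L'=L$. In particular $\eta$ factors through an embedding of
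$\partial\G$.

\begin{lem}\label{lem:hilbert}
The maps $\dev:F_t\to C_t$ are homeomorphisms, and uniform quasi-isometries for
the Hilbert metrics. Each $C_t$ is strictly convex with $C^1$ boundary. The
induced boundary homeomorphisms $\sigma(t,\cdot):\partial\G\to\partial C_t$, and
the tangent lines at the points $\sigma(t,s)$, are continuous in $(t,s)$.
\end{lem}

\begin{proof}
Choose an equivariant continuous family of Euclidean norms on $V$, up to scale,
indexed by $x\in\widetilde M$. For $x\in F_t$, let $w(x)>0$ be the area, in the
corresponding round metric, of the convex set of lines of $\eta(t)$ that miss
$C_t$. The function $w$ descends to $M$ and is upper semicontinuous. Along a
leaf it changes by a bounded factor over a bounded distance. By Baire's theorem
it is bounded below on some open set. Since the foliation is minimal, it is
bounded below on $M$. By compactness, $C_t$ also contains a disc of uniform
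radius around $\dev(x)$.

These two bounds show that the pull-back of the Hilbert metric to $F_t$ is
uniformly bi-Lipschitz to the metric induced by a Riemannian metric on the
projective manifold $M$. So it is complete, and $F_t\to C_t$ is a covering, hence
a homeomorphism. By compactness of $M$, these metrics are uniformly
quasi-isometric to $\HH^2$. A Gromov hyperbolic Hilbert geometry is strictly
convex with $C^1$ boundary, and this boundary is its Gromov boundary
\cite{KN,Benoist}.

Let $t_j\to t$. By the two bounds, any limit of the $C_{t_j}$ is a properly
convex domain containing $C_t$. Each of its points is the image of a bounded
sequence $x_j\in F_{t_j}$, so it lies in $C_t$. Thus $C_{t_j}\to C_t$. The
continuity of $\sigma$ follows from the Morse lemma. That of the tangent lines
follows from the uniqueness of supporting lines.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:four}]
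Let $t$ be an attracting fixed point of $g\in\Pi$ and $s$ an adjacent repelling
fixed point. On $\eta(t)$, the map $\hol(g)$ fixes $e_1=\sigma(t,\bar t\,)$,
$e_3=\sigma(t,\bar s)$, and the intersection $e_2$ of the tangent lines at these
points. Its dynamics on $\partial C_t$ shows that the moduli of the eigenvalues
satisfy $\lambda_1>\lambda_2>\lambda_3$. The same holds for $g^{-1}$ on
$\eta(s)$.

Let $K\subset V$ be the intersection of all the planes $\eta(t')$. The set of
$t'\in L$ with $\sigma(t',\bar t')\in K$ is closed and invariant, so it is empty
or all of $L$. Suppose that it is all of $L$. If $\dim K=1$, the eigenvalue of
$\hol(g)$ on $K$ is larger than two others and smaller than two others, which is
absurd. So $\dim K=2$. By \eqref{eq:ball} the line $K$ misses $C_t$ and $C_s$,
so it is tangent to them at $\sigma(t,\bar t\,)$ and $\sigma(s,\bar s)$. Hence
both eigenvalues of $\hol(g)$ on $K$ lie strictly between its eigenvalues on
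$V/K$.

We exclude this as in \cite{GW}. The point $\sigma(t,\bar t\,)$ is the
attracting point of $\hol(g)$ in $\PP(K)$. So by density
$t'\mapsto\sigma(t',\bar t')$ factors through a nonconstant curve
$\partial\G\to\PP(K)$. Likewise $\eta$ is a nonconstant curve in
$\PP((V/K)^*)$. The actions on $\PP(K)$ and $\PP(V/K)$ therefore factor through
$\G$, and on a subgroup of finite index they are discrete and faithful
representations into $\PSL_2(\RR)$ \cite[Appendix~A]{GW}. Every closed geodesic
is strictly shorter for the first than for the second. This contradicts
Thurston's theorem \cite[Theorem~3.1]{Thurston} that, for two distinct points of
Teichm\"uller space, some geodesic is longer for the first.

So $e_1\notin K$. By Lemma~\ref{lem:portion}(2), $e_1\notin\eta(t')$ for some
$t'$ between $t$ and $s$. Under $g^{-j}$, the line $\eta(t')\cap\eta(t)$
converges both to $\eta(s)\cap\eta(t)$ and to the line $e_2e_3$. By density and
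Lemma~\ref{lem:hilbert}, $\eta(s)\cap\eta(t)$ is the tangent line to $C_t$ at
$\sigma(t,\bar s)$ whenever $\bar s\neq\bar t$. Three distinct tangent lines
have no common point, so $\eta$ is convex. As before, $\hol$ factors through a
Hitchin representation $\rho$ with $\xi^3=\eta$.

Finally $C_t$ is the interior of the set of points of $\xi^3(\bar t\,)$ that lie
on no other plane $\xi^3(s)$. The same description holds for the leaves of the
structure of \cite{GW}. As $\dev$ is injective on each leaf, the two structures
are isomorphic leaf by leaf.
\end{proof}

\appendix

\section{Auxiliary Results}\label{sec:appendix}

\subsection{Osculating Hyperplanes}\label{sec:duality}
Let $c:\RR\to\RR^k$ be a convex curve. The affine determinant of
$c(u_0),\dots,c(u_k)$ has constant sign for $u_0<\dots<u_k$. So for each set $Y$
of $k$ parameters there is an affine function $h_Y$, unique up to a positive
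factor, such that $h_Y\circ c$ vanishes on $Y$ and has sign
$(-1)^{\#\{y\in Y\mid y>u\}}$ at every $u\notin Y$. Call a nonzero affine
function \emph{osculating at $u$} if it is a limit of functions $h_Y$ with
$Y\to\{u\}$. The following duality is classical for differentiable curves. We
include a proof since we assume no regularity.

\begin{lem}\label{lem:dual}
Functions $h_0,\dots,h_k$ that are osculating at $k+1$ distinct parameters are
linearly independent.
\end{lem}

\begin{proof}
We first show that $h_{Y_0},\dots,h_{Y_k}$ are independent when
$Y_0<\dots<Y_k$. List the union of these sets as $u_1<\dots<u_m$, and let $f_j$
be the function associated to $\{u_j,\dots,u_{j+k-1}\}$. Choose
$u_m<w_0<\dots<w_k$ and consider the matrix $(f_j(c(w_b)))$, with rows indexed
by $b$. Let $0\leq r\leq k$. The functions $f_j,\dots,f_{j+r}$ are independent,
as one sees by evaluating at $u_{j+r-1},\dots,u_j$. They vanish at the $k-r$
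parameters $u_{j+r},\dots,u_{j+k-1}$, so no nontrivial combination of them
vanishes at $w_0,\dots,w_r$. Thus the minors on the first $r+1$ rows and on
consecutive columns are nonzero. Their sign depends only on $r$, because the
space of ordered configurations is connected.

Fekete's lemma \cite[Chapter~2]{Pinkus} says that if all maximal minors of the
first $r$ rows have one strict sign, and the maximal minors of the first $r+1$
rows on consecutive columns have one strict sign, then all maximal minors of the
first $r+1$ rows have the latter sign. By induction on $r$, any $k+1$ of the
$f_j$ are independent. By connectedness again,
$\det(h_{Y_0},\dots,h_{Y_k})$ has a constant sign, say positive.

Next let $a<u<b$ lie outside a set $Y$ of $k-1$ parameters. Then
$h_{Y\cup\{u\}}$ is a linear combination of $h_{Y\cup\{a\}}$ and
$h_{Y\cup\{b\}}$. Comparing signs at $a$ and at $b$ shows that both coefficients
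are positive.

Order the given parameters and surround them by disjoint intervals
$I_0<\dots<I_k$. In $I_i$ fix distinct points $a_1,\dots,a_k$ to the left of the
$i$-th parameter and $b_1,\dots,b_k$ to its right. If $Y$ is close to that
parameter, we can replace its $l$-th element by $a_l$ or $b_l$, for
$l=1,\dots,k$ in turn. This puts $h_Y$ in the convex cone generated by $2^k$
fixed functions $h_{Y'}$ with $Y'\subset I_i$. This cone is closed, so it
contains $h_i$. By multilinearity, $\det(h_0,\dots,h_k)>0$.
\end{proof}

\subsection{Groups Acting on the Line and the Circle}
All actions preserve the orientation. An action on a line or a circle is
\emph{proximal} if every compact interval can be mapped into every nonempty open
set.

\begin{fact}[H\"older, Solodov; see {\cite[Section~6]{Ghys01}}]
\label{fact:solodov}
A group of homeomorphisms of $\RR$ whose nontrivial elements have at most one
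fixed point is metabelian.
\end{fact}

\begin{fact}[Malyutin \cite{Malyutin}; see also {\cite[Theorem~4.2]{LM}}]
\label{fact:malyutin}
A minimal action on $\RR$ is conjugate to an action by translations, or is
proximal, or commutes with a homeomorphism $z$ without fixed points and is
proximal on $\RR/z$.
\end{fact}

\begin{fact}[\cite{Tukia,Gabai,CJ} for discrete groups, \cite{Hinkkanen}
otherwise]\label{fact:convergence}
Let $H$ be a group of homeomorphisms of the circle. Suppose that every sequence
in $H$ has a subsequence $\g_j$ such that either $\g_j$ converges uniformly to a
homeomorphism, or there are points $a,b$ with $\g_j\to a$ locally uniformly
outside $b$ and $\g_j^{-1}\to b$ locally uniformly outside $a$. Then $H$ is
topologically conjugate to a subgroup of $\PSL_2(\RR)$.
\end{fact}

\subsection{Amenable Actions}

\begin{fact}[Zimmer \cite{Zimmer}, after Carri\`ere and Ghys \cite{CaGh}]
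\label{fact:zimmer}
Let $H$ be a countable subgroup of a connected Lie group $G$ whose action on $G$
by translations is amenable. Then the identity component of the closure of $H$
is solvable.
\end{fact}

The action is amenable as soon as there is a sequence of Borel families
$(\mu_{x,j})_{x\in G}$ of probability measures on $H$ with
$\|\mu_{hx,j}-h_*\mu_{x,j}\|_1\to0$ for all $h$ and $x$ \cite{AR}.

\end{document}
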